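\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\RG}{\mathrm{RG}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\CAT}{\mathrm{CAT}}

\begin{document}

\title{Rank, expansion and Heegaard genus of hyperbolic $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We bound the rank of the fundamental group of a hyperbolic $3$-manifold from below by an absolute constant times the product of its Cheeger constant and its volume.

It follows that in every lattice of $\mathrm{SL}(2,\mathbb{C})$ the rank gradient depends on the normal chain, so none of these lattices has fixed price. We also deduce that the Heegaard genus of a closed hyperbolic $3$-manifold is at most exponential in the rank.
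\end{abstract}

\section{Introduction}

For a finitely generated group $\Gamma$, write $d(\Gamma)$ for the least size of a generating set. A \emph{chain} is a descending sequence $\Gamma=\Gamma_0\geq\Gamma_1\geq\ldots$ of finite index subgroups, and its \emph{rank gradient} is
\begin{equation*}
\RG(\Gamma,(\Gamma_n))=\lim_{n\to\infty}\frac{d(\Gamma_n)-1}{|\Gamma:\Gamma_n|}.
\end{equation*}
The chain is \emph{Farber} if $\Gamma$ acts essentially freely on the inverse limit of the coset spaces. Normal chains with trivial intersection are examples. The chain has \emph{property} $(\tau)$ if the Schreier graphs of the coset spaces are expanders.

Unless stated otherwise, a hyperbolic $3$-manifold $M$ is connected, orientable, complete and of finite volume. Its \emph{rank} is $r(M)=d(\pi_1(M))$. For closed $M$ the Heegaard genus $g(M)$ is at least $r(M)$. The \emph{Cheeger constant} $h(M)$ is the infimum of $P(E)/\vol(E)$ over all $E\subset M$ with $0<\vol(E)\leq\vol(M)/2$, where the \emph{perimeter} $P(E)$ is the area of the boundary of $E$.

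Our first theorem says that expansion forces the rank to be large.

\begin{theorem}
\label{cheeger}Every hyperbolic $3$-manifold $M$ has a subset of volume $\vol(M)/2$ and perimeter at most $4\pi(r(M)-1)$. In particular,
\begin{equation*}
r(M)-1\geq\frac{h(M)\,\vol(M)}{8\pi}.
\end{equation*}
\end{theorem}

Lackenby \cite{lack} proved this inequality with the Heegaard genus in place of the rank. For the rank, Biringer and Souto \cite{BS1} proved a finiteness theorem for closed manifolds of bounded rank whose injectivity radius and spectral gap are bounded below. Theorem \ref{cheeger} does not involve the injectivity radius. It gives the right order of magnitude for expanding manifolds, since the rank is always $O(\vol(M))$.

Ab\'{e}rt and Nikolov \cite[Theorem 1]{AN} showed that the rank gradient of a Farber chain is one less than the cost of the action on the inverse limit. They deduced that at least one of two statements is false: that $g(M)=r(M)$ for all closed hyperbolic $3$-manifolds, and that every countable group has \emph{fixed price}, meaning that all its essentially free probability measure preserving actions have the same cost. Both are now known to be false. Li \cite{li} made $g(M)-r(M)$ arbitrarily large, and a recent preprint of OpenAI \cite{oai} shows that a certain amalgam of a free group and a direct product does not have fixed price. These results do not decide the question behind the dichotomy.

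\medskip

\noindent\textbf{Independence problem.} \emph{Do all Farber chains of a group have the same rank gradient? In particular, is this so for lattices in $\mathrm{SL}(2,\mathbb{C})$?}

\medskip

The answer is negative for every such lattice, already for normal chains.

\begin{theorem}
\label{gradient}Let $\Gamma$ be a lattice in $\mathrm{SL}(2,\mathbb{C})$ or $\mathrm{PSL}(2,\mathbb{C})$.
\begin{enumerate}
\item If $\Gamma$ is torsion-free, every chain in $\Gamma$ with property $(\tau)$ has positive rank gradient.
\item The rank gradients of the normal chains in $\Gamma$ with trivial intersection take infinitely many values, including $0$.
\item $\Gamma$ has free ergodic profinite actions of infinitely many different costs. In particular, it does not have fixed price.
\end{enumerate}
\end{theorem}

So fixed price fails for some torsion-free word hyperbolic groups, for all hyperbolic knot groups and for $\mathrm{SL}(2,\mathbb{Z}[i])$. All of these have vanishing first $L^2$ Betti number, so the rank gradient of a normal chain with trivial intersection can exceed that number.

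We then turn to the other side of the dichotomy. Whether $g(M)$ is bounded by any function of $r(M)$ is recorded as an open question by Zevenbergen \cite{zev}, who treats closed arithmetic manifolds. Biringer and Souto \cite{BS2} gave a bound that also depends on the injectivity radius.

\begin{theorem}
\label{genus}There is an absolute constant $C$ such that every closed hyperbolic $3$-manifold satisfies
\begin{equation*}
g(M)\leq e^{Cr(M)}.
\end{equation*}
If $M$ is not Haken, or if the first positive eigenvalue of its Laplacian satisfies $\lambda_1(M)\geq3/4$, then $g(M)\leq Cr(M)$.
\end{theorem}

The eigenvalue bound holds for congruence subgroups of the norm one group of an order in a quaternion algebra (see \cite{BuSa}). These give the towers on which fixed price would have made $g/r$ unbounded, by the argument of \cite{AN}. In fact the ratio is bounded on them. We do not prove a linear bound for all $M$.

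\medskip

To prove Theorem \ref{cheeger} we project a growing convex polytope to $M$. Whenever its image lies in a mean convex submanifold $W$, we pass to a cover of $W$ whose fundamental group has $r(M)$ generators. There the image is enclosed by a surface of total genus at most $r(M)$, which we straighten without crossing the polytope. Wrapping surfaces around an obstacle in a cover of a submanifold is an idea from the proofs of tameness by Calegari and Gabai \cite{CG} and Soma \cite{soma}; see also \cite{agoltame}. The curvature bound for the complement of the obstacle is an instance of two-convexity, as presented in \cite{AKP}. We make no use of the methods of \cite{oai}.

\medskip

Section \ref{polytopes} constructs the polytopes and the cover. Section \ref{perimeter} uses them to sweep out $M$ and proves Theorem \ref{cheeger}. Theorem \ref{gradient} is derived in Section \ref{lattices} and Theorem \ref{genus} in Section \ref{heegaard}.

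\section{Polytopes and curvature \label{polytopes}}

In this section we attach a family of polytopes to a generating set and show that their complements, in suitable covers, are negatively curved.

Let $M=\mathbb{H}^3/\Gamma$ be closed, with projection $p:\mathbb{H}^3\to M$. Let $s_1,\ldots,s_k$ generate $\Gamma$, where $k=r(M)\geq2$, and put
\begin{equation*}
a=4\pi(k-1).
\end{equation*}
The function $\sum_i\mathrm{dist}(x,s_ix)^2$ on $\mathbb{H}^3$ is proper, because $\Gamma$ fixes no point at infinity. Let $o$ be a minimum point. The gradient vanishes at $o$, so some combination with positive coefficients of the $2k$ unit vectors pointing to the $s_i^{\pm1}o$ is zero. Hence these vectors do not lie in an open hemisphere.

Let $R$ be a metric rose with $k$ petals, mapped to $M$ so that the $i$-th petal runs along $p([o,s_io])$ at unit speed. Lift this to a map $\rho:\widetilde{R}\to\mathbb{H}^3$ of universal covers taking the base vertex to $o$. The map $\rho$ is \emph{balanced}: at every point of the tree $\widetilde{R}$, the images of the outgoing directions do not lie in an open hemisphere.

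Let $Z_0\subset\widetilde{R}$ be the union of the $k$ edges from the base vertex that correspond to $s_1,\ldots,s_k$. It maps onto $R$. Let $Z_t$ be its closed $t$-neighbourhood in $\widetilde{R}$, and set
\begin{equation*}
D_t=\text{the convex hull of }\rho(Z_t),\qquad K_t=p(D_t).
\end{equation*}
The $D_t$ are compact convex polytopes that increase continuously with $t$.

\begin{lemma}
\label{basic}For $t>0$ the polytope $D_t$ has nonempty interior. For small $t>0$ the area of $\partial D_t$ is less than $a$. For large $t$ we have $K_t=M$.
\end{lemma}

\noindent\textbf{Proof.} Let $L$ be the smallest totally geodesic subspace containing $o$ and all the $s_i^{\pm1}o$. Suppose that $D_t$ lies in a plane, for some $t>0$. Then $L$ and $s_iL$ lie in this plane and both contain $[o,s_io]$. Whether $L$ is a line or a plane, we get $s_iL=L$ for all $i$. This is impossible for a lattice.

The polytope $D_0$ has at most $k+1$ vertices. So its boundary, counted twice if $D_0$ is flat, consists of at most $2k-2$ triangles and has area at most $2\pi(k-1)<a$. The second claim follows, since boundary area is continuous on compact convex sets.

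Finally, the convex hull of the orbit $\Gamma o$ is $\mathbb{H}^3$, so $D_t$ eventually contains a fundamental domain. $\square$

\bigskip

Call $W\subset M$ \emph{mean convex} if it is a compact connected smooth $3$-dimensional submanifold whose boundary is nonempty and has positive mean curvature. The sign is chosen so that round balls qualify.

By Alexander, Berg and Bishop \cite{ABB}, a Riemannian manifold with boundary is locally $\CAT(-1)$ provided that the sectional curvature is at most $-1$ in the interior, and that the curvature of the boundary is at most $-1$ on those tangent planes all of whose normal curvature vectors point outward. A mean convex $W$ has no such planes, so it is locally $\CAT(-1)$.

For the rest of the section, fix $t>0$ and a mean convex $W$ with $K_t\subset\mathrm{int}\,W$. The rose maps into $W$. Let $\widehat{W}$ be the cover of $W$ corresponding to the image of $\pi_1(R)$ in $\pi_1(W)$. Then both $R\to W$ and $p:D_t\to W$ lift to $\widehat{W}$, and we choose the lifts to agree at the base point. Let $\psi:D_t\to\widehat{W}$ be the second lift, and let $\widehat{K}=\psi(D_t)$. By uniqueness of lifts, $\psi\circ\rho$ agrees on $Z_t$ with the composite $\widetilde{R}\to R\to\widehat{W}$.

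\begin{lemma}
\label{core}There is a compact smooth submanifold $Y\subset\mathrm{int}\,\widehat{W}$ with $\widehat{K}\subset\mathrm{int}\,Y$ such that the genera of the components of $\partial Y$ add up to at most $k$.
\end{lemma}

\noindent\textbf{Proof.} Being compact and locally $\CAT(-1)$, the manifold $W$ is aspherical and $\pi_1(W)$ contains no $\mathbb{Z}^2$. As $M$ contains no fake cells, $W$ is irreducible. It has nonempty boundary, so its interior carries a complete hyperbolic metric, possibly of infinite volume, by Thurston's hyperbolization theorem (see \cite{kap}).

A complete hyperbolic $3$-manifold with finitely generated fundamental group is the interior of a compact manifold \cite{agoltame,CG}. This applies to $\mathrm{int}\,\widehat{W}$. Let $Y$ be the complement of a thin collar in that compact manifold. Then $\pi_1(Y)=\pi_1(\widehat{W})$ has $k$ generators, and Poincar\'{e} duality gives $b_1(\partial Y)\leq2b_1(Y)\leq2k$. $\square$

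\bigskip

Let $z\in\widehat{K}$. For each of the finitely many $y\in\psi^{-1}(z)$, the directions at $y$ pointing into $D_t$ give a connected polygonal subset $C_y$ of the unit tangent sphere $S^2$ at $z$. Near $z$, the set $\widehat{K}$ is the cone over $L_z=\bigcup_yC_y$.

\begin{lemma}
\label{links}No component of $L_z$ lies in an open hemisphere.
\end{lemma}

\noindent\textbf{Proof.} If $y$ is not a vertex of $D_t$, then $C_y$ contains two antipodal points. If $y$ is a vertex, then $y=\rho(q)$ for some $q\in Z_t$. Choose $q'\in Z_0$ with the same image in $R$ as $q$, and put $y'=\rho(q')$. Then $\psi(y')=z$. Since $t>0$, the set $C_{y'}$ contains all directions of $R$ at the common image of $q$ and $q'$, so it does not lie in an open hemisphere. The set $C_y$ contains at least one of these directions, so it meets $C_{y'}$. $\square$

\bigskip

Let $Q$ be the completion of $\widehat{W}\setminus\widehat{K}$ in its path metric, taken componentwise. The natural map $Q\to\widehat{W}$ is $1$-Lipschitz and misses the interior of $\widehat{K}$.

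\begin{lemma}
\label{cat}The universal cover of each component of $Q$ is $\CAT(-1)$.
\end{lemma}

\noindent\textbf{Proof.} By the Cartan--Hadamard theorem \cite[II.4.1]{BH}, it suffices to show that $Q$ is locally $\CAT(-1)$. Away from $\widehat{K}$ this holds because it holds for $W$. Near a point over $z\in\widehat{K}$, the space $Q$ is the hyperbolic cone over the path completion $\Sigma$ of a component of $S^2\setminus L_z$. We must check that $\Sigma$ is $\CAT(1)$ \cite[II.3.14]{BH}. It is a compact spherical surface with polygonal boundary, hence locally $\CAT(1)$. So it is enough to exclude a closed geodesic $c$ of length less than $2\pi$ \cite[II.4.16]{BH}.

The image of such a $c$ in $S^2$ lies in an open hemisphere. Choose an open convex polygon $\Delta$ that contains this image and has its closure in the hemisphere. By Lemma \ref{links} the set $L_z\cup(S^2\setminus\Delta)$ is connected. Hence every component of $\Delta\setminus L_z$ is simply connected, and $c$ lies in the completion of one of them.

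Central projection takes this component to a simply connected Euclidean polygon, whose path completion is $\CAT(0)$. The projection preserves straight segments and the property of an angle being at least $\pi$. So it takes $c$ to a closed local geodesic in a $\CAT(0)$ space, a contradiction. $\square$

\section{Perimeter and rank \label{perimeter}}

In this section we enclose $K_t$ in sets of perimeter at most $a$, and then let $t$ grow. We keep the notation of Section \ref{polytopes}.

We work with sets of finite perimeter, up to null sets, and write $|E|$ for the volume. We need four standard facts (see \cite{maggi}, and \cite{morgan} for regularity in Riemannian manifolds).

\begin{itemize}
\item[(P1)] The subsets of $M$ with perimeter at most a given number form a compact family in $L^1$, and $P$ is lower semicontinuous.
\item[(P2)] $P(E\cup F)+P(E\cap F)\leq P(E)+P(F)$.
\item[(P3)] The total variation of an integer valued function $f$ is $\sum_jP(\{f\geq j\})$. Consequently, taking the image of a relatively compact set under a local isometry does not increase perimeter: apply the formula to the number of preimages in the set.
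\item[(P4)] Let $\varphi$ be smooth. If $F\subset M$ minimizes $P(F)-\int_F\varphi$ among its modifications in small balls, then $F$ is a compact smooth submanifold whose boundary has mean curvature $\varphi$.
\end{itemize}

\begin{proposition}
\label{enclose}Let $t>0$ and let $W$ be mean convex with $K_t\subset\mathrm{int}\,W$. Then there is a set $E$ with $K_t\subset E\subset W$ and $P(E)\leq a$.
\end{proposition}

\noindent\textbf{Proof.} Take $Y$ from Lemma \ref{core}. The components $S_1,\ldots,S_m$ of $\partial Y$ lie in $Q$, and their genera $g_j$ satisfy $\sum_j\max(g_j-1,0)\leq k-1$. By Lemma \ref{cat}, the spheres among them are null-homotopic in $Q$.

Fix $n\geq1$. If $g_j\geq1$, choose a connected $n$-sheeted cover of $S_j$ and a one-vertex triangulation of it. There are $4n(g_j-1)+2$ triangles. Homotope the edges to local geodesics in $Q$, keeping the vertex fixed. The boundary of each triangle now lifts to a geodesic triangle in a $\CAT(-1)$ space. By Reshetnyak's majorization theorem \cite{resh}, it bounds a $1$-Lipschitz image of a solid hyperbolic triangle, of area less than $\pi$. The resulting map of the surface is Lipschitz homotopic to the original one, by geodesic homotopy in the universal cover.

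Thus $n\,\partial Y$ is homologous in $Q$ to a Lipschitz cycle of area at most $na+2\pi m$. Map the homology to $\widehat{W}$ and add it to $nY$. We obtain a Lipschitz $3$-chain in $\widehat{W}$ whose boundary has area at most $na+2\pi m$. Let $f$ be its signed multiplicity, extended by zero to an outer collar of $\widehat{W}$. This function is integer valued and compactly supported, and its total variation is at most $na+2\pi m$. The homology misses the interior of $\widehat{K}$, so $f=n$ there.

By (P3), one of the sets $\{f\geq j\}$ with $1\leq j\leq n$ has perimeter at most $a+2\pi m/n$. Its image in $M$ lies between $K_t$ and $W$ and obeys the same bound. Let $n\to\infty$ and use (P1). $\square$

\bigskip

Fix $\delta>0$. Call $E\subset M$ \emph{reachable} if there are sets $\emptyset=E_0\subset E_1\subset\cdots\subset E_m=E$ with
\begin{equation}
P(E_i)\leq a+\delta\quad\text{and}\quad|E_i\setminus E_{i-1}|\leq\delta\qquad(1\leq i\leq m).  \label{chain}
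\end{equation}
Deleting superfluous terms, we may assume $m\leq2|M|/\delta+1$. So by (P1) the reachable sets form a compact family. The next lemma is a familiar device for making sweepouts monotone; compare \cite{CL}.

\begin{lemma}
\label{down}Let $F$ be reachable and let $E\subset F$. If $P(E)\leq P(E')$ whenever $E\subset E'\subset F$, then $E$ is reachable.
\end{lemma}

\noindent\textbf{Proof.} Intersect a sequence $(F_i)$ ending in $F$ with $E$. By (P2), we have $P(F_i\cap E)\leq P(F_i)+P(E)-P(F_i\cup E)\leq P(F_i)$. $\square$

\begin{theorem}
\label{sweep}For every $\delta>0$, the closed manifold $M$ is itself reachable.
\end{theorem}

\noindent\textbf{Proof.} Suppose not. Let $I$ be the set of $t>0$ for which some reachable set of perimeter at most $a$ contains $K_t$.

Small $t$ belong to $I$. Indeed, intersect $D_t$ with balls of growing radius about an interior point. The boundary areas of these convex sets are at most that of $D_t$, which is less than $a$. Their images in $M$ show that $K_t$ is reachable.

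By Lemma \ref{basic}, $I$ is bounded. By compactness and the continuity of $D_t$, it contains its supremum $t$. Let $E\supset K_t$ be reachable with $P(E)\leq a$. We shall find $t'>t$ in $I$.

First we enlarge $E$. The set $K_t$ is a finite union of small embedded convex polytopes $\sigma$ with nonempty interior. Let $\sigma_\eta$ be the $\eta$-neighbourhood of one of them. As $\eta\to0$, we have $P(\sigma_\eta)\to P(\sigma)$, and $E\cap\sigma_\eta\to\sigma$ in $L^1$. Hence (P1) and (P2) give $\limsup P(E\cup\sigma_\eta)\leq P(E)$. Treating the polytopes one at a time, we find $E^+\supset E$ that contains an open neighbourhood $U$ of $K_t$ and satisfies
\begin{equation*}
P(E^+)\leq a+\delta/2,\qquad|E^+\setminus E|\leq\delta.
\end{equation*}
In particular, $E^+$ is reachable.

Cover $K_t$ by the interiors of finitely many embedded closed balls $B\subset U$ of volume at most $\delta$. On each $B$, extend the outer unit normal to a smooth vector field of norm at most $1$, and let $b$ bound all the divergences. The divergence theorem gives
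\begin{equation}
P(B)\leq P(F\cap B)+b\,|B\setminus F|\qquad\text{for all }F.  \label{ball}
\end{equation}
Choose a smooth function $\varphi>0$ on $M$ with $\varphi>b$ on these balls and $\int_{M\setminus U}\varphi\leq\delta/2$. Let $F$ minimize
\begin{equation*}
J(F)=P(F)+\int_{M\setminus F}\varphi
\end{equation*}
among reachable sets. Then $J(F)\leq J(E^+)\leq a+\delta$.

We claim that $J(F)\leq J(F')$ whenever $|F'\setminus F|\leq\delta$. If $F'\supset F$ and $J(F')<J(F)$, then $P(F')\leq a+\delta$, so $F'$ is reachable, which is absurd. If $F'\subset F$, let $F''$ minimize $J$ among all subsets of $F$. Since $\varphi>0$, Lemma \ref{down} shows that $F''$ is reachable, so $J(F)\leq J(F'')\leq J(F')$. The general case follows from these two and the inequality $J(F\cup F')+J(F\cap F')\leq J(F)+J(F')$.

By the claim and (P4), $F$ is a smooth submanifold whose boundary has positive mean curvature. Moreover, $F$ contains each of our balls. For otherwise (P2) and (\ref{ball}) would give
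\begin{equation*}
J(F\cup B)-J(F)\leq P(B)-P(F\cap B)-\int_{B\setminus F}\varphi<0.
\end{equation*}
Since $F\neq M$, the component $W$ of $F$ containing $K_t$ is mean convex. Also $K_{t'}\subset\mathrm{int}\,W$ for some $t'>t$.

Now minimize the perimeter among the sets between $K_{t'}$ and $F$. The minimizer has perimeter at most $a$ by Proposition \ref{enclose}, and it is reachable by Lemma \ref{down}. So $t'\in I$, a contradiction. $\square$

\bigskip

\noindent\textbf{Proof of Theorem \ref{cheeger}.} Let $M$ be closed. By Theorem \ref{sweep}, for each $\delta$ there is a set of perimeter at most $a+\delta$ whose volume is within $\delta$ of $|M|/2$. Let $\delta\to0$ and use (P1).

If $M$ has cusps, Thurston's Dehn surgery theorem \cite[Chapter 5]{thurston} provides closed hyperbolic fillings $M_n$ that converge geometrically to $M$, with $|M_n|\to|M|$. Their fundamental groups are quotients of $\pi_1(M)$. So $M_n$ has a subset of half its volume and of perimeter at most $4\pi(r(M)-1)$. Pull these subsets back by almost isometric embeddings of larger and larger compact parts of $M$. The volume left out tends to $0$. By the local form of (P1), a subsequence converges to a set as required. $\square$

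\section{Rank gradient and cost of lattices \label{lattices}}

In this section we apply Theorem \ref{cheeger} to towers of covers. By the Schreier inequality, $(d(H)-1)/|\Gamma:H|$ does not increase when $H$ is replaced by a finite index subgroup.

\bigskip

\noindent\textbf{Proof of Theorem \ref{gradient}.} For the first part, let $M=\mathbb{H}^3/\Gamma$ and $M_n=\mathbb{H}^3/\Gamma_n$. Truncate the cusps of $M$, if there are any, to get a compact manifold $N$ with $|N|\geq\frac34|M|$. Let $N_n$ be its preimage in $M_n$. We use the standard comparison between the covers of a compact manifold and their Schreier graphs (\cite{brooks}, \cite[Chapter 4]{lub}). By property $(\tau)$, it gives $c>0$ such that
\begin{equation*}
P(E)\geq c\,\min(|N_n\cap E|,|N_n\setminus E|)
\end{equation*}
for all $n$ and all $E\subset M_n$. For the set $E$ of Theorem \ref{cheeger}, both volumes are at least $|M_n|/4$. Therefore
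\begin{equation*}
\frac{d(\Gamma_n)-1}{|\Gamma:\Gamma_n|}\geq\frac{c\,|M|}{16\pi}>0.
\end{equation*}

For the second part, recall that hyperbolic $3$-manifolds virtually fiber over the circle, by Agol \cite{agol} and Wise \cite{wise}. The cyclic covers dual to a fibration have bounded rank. Hence for every $\varepsilon>0$ there is a torsion-free normal subgroup $H$ of finite index in $\Gamma$ with
\begin{equation*}
\frac{d(H)-1}{|\Gamma:H|}<\varepsilon.
\end{equation*}
Intersecting such subgroups, for $\varepsilon\to0$, with the terms of a normal chain with trivial intersection gives such a chain of rank gradient $0$.

Now fix $\varepsilon$ and $H$. We find an expanding chain in $H$, following the approach of Long, Lubotzky and Reid \cite{LLR}. By local rigidity, the adjoint representation of $\Gamma$ is defined over a number field. Restricting scalars gives a homomorphism $\Gamma\to\mathrm{GL}(l,\mathbb{Z}[1/q_0])$ that is injective on $H$. The complex Zariski closure of $H$ lies in a product of copies of $\mathrm{PGL}(2,\mathbb{C})$. It maps onto each factor, since $H$ embeds in each factor and is not virtually soluble. So its identity component is semisimple, and hence perfect.

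Under this condition, Salehi Golsefidy and Varj\'{u} \cite[Theorem 1]{SGV} prove that the Cayley graphs of the reductions of $H$ modulo the square-free integers prime to $q_0$ are expanders. Let $H_n$ be the kernel of the reduction of $H$ modulo the product of the first $n$ primes not dividing $q_0$. The $H_n$ are nested, normal in $\Gamma$, and intersect trivially. The first part, applied to $H$, gives
\begin{equation*}
0<\RG(\Gamma,(H_n))<\varepsilon.
\end{equation*}
Since $\varepsilon$ is arbitrary, infinitely many values occur.

The third part follows from the second and \cite[Theorem 1]{AN}. $\square$

\bigskip

\noindent\textbf{Remark.} The Multiplicativity of cost-1 problem of \cite{AN} also has a negative answer for every such $\Gamma$. If a free action on $X$ has cost $1+\varepsilon>1$ and $H$ is as above, then
\begin{equation*}
\mathrm{cost}(H,X)-1\leq d(H)-1<|\Gamma:H|\,(\mathrm{cost}(\Gamma,X)-1).
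\end{equation*}

\section{Heegaard genus \label{heegaard}}

In this section we first use Theorem \ref{sweep} to cut $M$ into pieces of small Heegaard genus, and then bound the number of pieces. Throughout, $M=\mathbb{H}^3/\Gamma$ is closed, $k=r(M)$, and all implied constants are absolute.

We need the triangulation of the thick part due to J\o rgensen and Thurston (\cite[Section 5.11]{thurston}; see \cite{KR} for the details). It is obtained by cutting each Voronoi cell of a net into boundedly many tetrahedra. It gives a compact triangulated submanifold $M_0\subset M$ with the following properties. The complement of $M_0$ is a disjoint union of open solid tori, the \emph{tubes}. The lifts of the tetrahedra to $\mathbb{H}^3$ have diameter at most $1/2$, and every ball of radius $2$ meets $O(1)$ of them. In particular, there are $O(|M|)$ tetrahedra and $g(M)=O(|M|)$.

\begin{lemma}
\label{pieces}There are an integer $G=O(k)$ and a possibly empty family of disjoint closed orientable incompressible surfaces in $M$, each of genus at most $G$, that cut $M$ into pieces with Heegaard splittings of genus at most $G$.
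\end{lemma}

\noindent\textbf{Proof.} For each tetrahedron $\sigma$, choose a point $x_\sigma$ in a lift of $\sigma$. For $E\subset M$, let $\theta_\sigma(E)$ be the proportion of the unit ball about $x_\sigma$ that lies in $p^{-1}(E)$. Take a sequence $(E_i)$ as in (\ref{chain}) that ends in $M$, with $\delta\leq1$ so small that each $\theta_\sigma$ changes by at most $1/4$ in a step. Order the tetrahedra by the first $i$ for which $\theta_\sigma(E_i)>1/2$, breaking ties arbitrarily.

Let $X$ be the union of an initial segment of this order, and let $i$ be the index belonging to its last member. Call a triangle a \emph{frontier} triangle if it lies between a tetrahedron $\sigma$ in $X$ and a tetrahedron $\tau$ not in $X$. In that case $\theta_\sigma(E_i)>1/2$ and $\theta_\tau(E_i)\leq3/4$. By the relative isoperimetric inequality, $p^{-1}(E_i)$ has at least a fixed amount of perimeter in the ball of radius $2$ about $x_\sigma$. These balls and their translates have bounded overlap, so there are $O(P(E_i))=O(k)$ frontier triangles.

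Let $X'$ be the simplicial neighbourhood of $X$ in the second barycentric subdivision of $M_0$. Any simplex of $X$ that also belongs to a tetrahedron outside $X$ lies in a frontier triangle. So the part of $\partial X'$ outside $\partial M_0$ has $O(k)$ triangles. The rest of $\partial X'$ consists of whole boundary tori, together with subsurfaces of tori having $O(k)$ boundary curves in all. Fill in the tubes bounded by the whole tori. The boundary of the resulting manifold has total genus $O(k)$.

Adding the next tetrahedron changes this manifold, up to isotopy, by $O(1)$ handles: one for each new simplex and two for each new tube. Thus $M$ has a handle decomposition in which every intermediate boundary has total genus $O(k)$. Moving the $0$-handles to the start and the $3$-handles to the end only adds spheres to these boundaries.

Scharlemann and Thompson \cite{ST} assign to a surface the sum of $2g-1$ over its nonspherical components. They choose a handle decomposition that minimizes lexicographically the values of this sum on the levels following each batch of $1$-handles. In particular, the largest value is then $O(k)$. For irreducible $M$ they show that the nonspherical components of the levels following the batches of $2$-handles are incompressible, and that the former levels give Heegaard splittings of the pieces in between. $\square$

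\bigskip

Suppose that a piece is a product whose two ends come from different surfaces. Then delete one of these surfaces. This only adds a collar to another piece. Repeating this, we arrive at a family of $n$ surfaces for which either $n\leq1$ or no piece is a product.

Assume that $n\geq2$, and let $T$ be the dual tree of the lifted family. The group $\Gamma$ acts on $T$ without inversions, with finitely generated edge and vertex stabilizers. As no piece is a product, each edge stabilizer is a proper subgroup of both adjacent vertex stabilizers \cite[Theorem 10.2]{hempel}. Hence no vertex stabilizer fixes an edge, and $T$ has no proper invariant subtree. Also, no surface of the family cuts $M$ into $I$-bundles, since the other surfaces would be parallel to it. By Thurston and Bonahon \cite{bonahon}, all the surfaces are quasi-Fuchsian.

\begin{lemma}
\label{height}Let $e$ be an edge of $T$. A strictly increasing sequence of pointwise stabilizers of sets of edges containing $e$ has at most $3G$ terms.
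\end{lemma}

\noindent\textbf{Proof.} Let $F$ be the surface corresponding to $e$, and let $S=\pi_1(F)$ be the stabilizer of $e$. Its limit set $\Lambda(S)$ is a Jordan curve. For an edge $e'\neq e$, let $U(e')$ be the open Jordan disc at infinity that lies on the far side, as seen from $e$, of the lifted surface corresponding to $e'$.

Let $H\leq S$ be a nontrivial stabilizer of the given kind, and let $\gamma\in S\setminus H$. Then $\gamma$ moves some edge $e'$ fixed by $H$. The edges $e'$ and $\gamma e'$ are on the same side of $e$ and at the same distance from it. So $U(e')$ and $\gamma U(e')$ are disjoint and lie in the same disc $U$ bounded by $\Lambda(S)$. Any two points of $\Lambda(H)$ are joined by a crosscut of $U$ inside $U(e')$. Consequently no pair of points of $\Lambda(H)$ links a pair of points of $\gamma\Lambda(H)$ on $\Lambda(S)$.

Suppose that $H$ is cyclic and that $\gamma$ is a root of its generator. Then the finitely many disjoint discs $\gamma^iU(e')$ all contain crosscuts with the same two endpoints. This orders the discs linearly. The element $\gamma$ preserves the order and yet moves $U(e')$, which is impossible. So a cyclic $H$ is maximal cyclic in $S$, and our sequence has at most one such term.

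Now suppose that $H$ is not cyclic. Put a hyperbolic metric on $F$, identify $\Lambda(S)$ with $\partial\mathbb{H}^2$, and let $O_H$ be the interior of the convex hull of the infinite set $\Lambda(H)$. The absence of linked pairs gives $O_H\cap\gamma O_H=\emptyset$ for $\gamma\in S\setminus H$. So $H$ is the stabilizer of $O_H$ in $S$, and $O_H/H$ embeds in $F$. Having finite area, it is an open subsurface bounded by simple closed geodesics, or all of $F$.

If $H'$ is a later term, then $O_H\subsetneq O_{H'}$, so a boundary geodesic of $O_H/H$ lies in $O_{H'}/H'$. Thus the maximal number of disjoint simple closed geodesics in the open subsurface increases strictly along the sequence. It lies between $0$ and $3G-3$, so at most $3G-2$ terms are noncyclic. Allowing for the trivial group gives the bound. $\square$

\bigskip

The next proof adapts the weighted counting in the accessibility theorems of Linnell \cite{linnell}, Weidmann \cite{weidmann} and Hill \cite{hill}.

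\begin{lemma}
\label{count}We have $n\leq8^G(k-1)$.
\end{lemma}

\noindent\textbf{Proof.} For $H\leq\Gamma$, let $\Fix(H)$ be the set of edges of $T$ fixed by $H$. If it is empty, put $w(H)=0$. Otherwise put $w(H)=2^{-\ell}$, where $\ell$ is the largest number of steps in a strictly decreasing sequence of sets of this form from $\Fix(1)$ to $\Fix(H)$. By Lemma \ref{height}, $\ell<3G$.

The weight $w$ is invariant under conjugation and does not increase with $H$. If $H_0\leq H_1\cap H_2$, then
\begin{equation}
w(H_1)+w(H_2)\leq w(H_0)+w(\langle H_1,H_2\rangle).  \label{super}
\end{equation}
Indeed, if $\Fix(H_1)=\Fix(H_0)$, then $\Fix(\langle H_1,H_2\rangle)=\Fix(H_2)$ and equality holds. The same goes with the indices swapped. In the remaining case, both terms on the left are at most $w(H_0)/2$.

Define the weight of a $\Gamma$-orbit to be the weight of a point stabilizer. Consider connected $\Gamma$-graphs $X$ with finitely many orbits and an equivariant map to $T$ taking edges to edges. Let $\Phi(X)$ be the total weight of the edge orbits minus that of the vertex orbits. A suitably subdivided Cayley graph is such an $X$, with $\Phi(X)=k-1$, while $\Phi(T)\geq8^{-G}n$.

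A \emph{fold} identifies, equivariantly, two edges $e_1,e_2$ that have a common endpoint and the same image in $T$. Any two vertices with the same image can be identified by finitely many folds, because a closed path in $T$ backtracks. The same is then true for edges. The map to $T$ is onto, there are finitely many orbits, and the stabilizers in $T$ are finitely generated. So finitely many folds turn $X$ into $T$. It remains to show that a fold does not increase $\Phi$.

Let $v_1,v_2$ be the other endpoints of $e_1,e_2$, and let $E_i\leq V_i$ be the stabilizers of $e_i$ and $v_i$. If $e_2=\gamma e_1$, then $v_2=\gamma v_1$. The edges lose weight $w(E_1)-w(\langle E_1,\gamma\rangle)$ and the vertices lose $w(V_1)-w(\langle V_1,\gamma\rangle)$. By (\ref{super}), the first loss is at least the second.

If $e_1,e_2$ lie in different orbits, the edges lose
\begin{equation*}
L(E_1,E_2)=w(E_1)+w(E_2)-w(\langle E_1,E_2\rangle).
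\end{equation*}
By (\ref{super}), $L$ does not increase when either argument is enlarged. If $v_1,v_2$ lie in different orbits, the vertices lose $L(V_1,V_2)\leq L(E_1,E_2)$. Otherwise they lose at most $w(V_1)\leq w(E_1)\leq L(E_1,E_2)$. $\square$

\bigskip

\noindent\textbf{Proof of Theorem \ref{genus}.} Build $M$ as follows. Start with a collar of each of the $n$ surfaces, using at most $2G$ one-handles for each. Next fill in each of the at most $n+1$ pieces along its Heegaard splitting. The first compression body needs $O(G)$ one-handles. The second needs only one for each component of its inner boundary, besides handles of higher index. The Heegaard genus is at most the total number of one-handles, so
\begin{equation*}
g(M)=O((n+1)G).
\end{equation*}
Lemmas \ref{pieces} and \ref{count} now give $g(M)\leq e^{Ck}$. If $M$ is not Haken, then $n=0$ and $g(M)\leq G=O(k)$.

Finally, let $\lambda_1(M)\geq3/4$. Buser's inequality $\lambda_1\leq4h+10h^2$ \cite{buser} gives $h(M)>0.139$. By Theorem \ref{cheeger},
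\begin{equation*}
r(M)\geq1+\frac{\vol(M)}{181}.
\end{equation*}
Since $g(M)=O(\vol(M))$, the proof is complete. $\square$

\bigskip

\noindent\textbf{Remark.} Whether $g(M)/r(M)$ is bounded over all closed hyperbolic $3$-manifolds remains open. The exponential in our bound comes only from Lemma \ref{count}. By Lemma \ref{pieces}, a sequence on which the ratio tends to infinity must eventually consist of manifolds containing closed incompressible surfaces of genus $O(r(M))$.

\end{document}
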